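\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qus}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\length}{\operatorname{length}}

\title[Partial hyperbolicity without recurrence]{Partially Hyperbolic Dynamics in Dimension Three without Recurrence}
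\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study partially hyperbolic diffeomorphisms of closed 3-manifolds whose fundamental group is not virtually solvable, assuming nothing about recurrence or about the center. We prove that their branching foliations carry no invariant transverse measure, so that the leaves are Gromov hyperbolic. The main step is to find a closed center leaf in every boundary leaf with cyclic fundamental group.

Combined with work of Fenley--Potrie and Feng--Ures, this shows that every such diffeomorphism is accessible and, up to a finite lift and iterate, is a collapsed Anosov flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is \emph{partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles and an integer $N\geq1$ such that
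\[
\|Df^Nv^s\|<\min\{1,\|Df^Nv^c\|\}\quad\text{and}\quad \max\{1,\|Df^Nv^c\|\}<\|Df^Nv^u\|
\]
for all unit vectors $v^s,v^c,v^u$ of the three bundles at the same point. Such systems have been studied since the work of Brin and Pesin \cite{BP74}. In dimension three, two problems have guided the theory: to decide which of them are accessible, and to classify them by comparison with Anosov systems.

Feng \cite{Fen24} solved both problems for diffeomorphisms with quasi-isometric center whose non-wandering set $NW(f)$ is the whole manifold. The hypothesis on the center has since been removed by Fenley and Potrie \cite{FP25}, who still need a form of recurrence. In this paper we remove the recurrence hypothesis as well. All manifolds are connected and all diffeomorphisms are $C^1$.

\subsection{Accessibility in dimension three}

We call $f$ \emph{accessible} if any two points can be joined by a finite chain of stable and unstable arcs. Hertz, Hertz and Ures \cite{HHU08} conjectured that in dimension three ergodicity can fail only on a short list of manifolds with solvable fundamental group. The following non-conservative form of their conjecture is stated in \cite{FU26}.

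\begin{conj}[Hertz--Hertz--Ures Accessibility Conjecture]\label{conj}
If $M$ is a closed 3-manifold and $\pi_1(M)$ is not virtually solvable, then every partially hyperbolic diffeomorphism of $M$ is accessible.
\end{conj}

The first main theorem of \cite{Fen24} is the case of quasi-isometric center and $NW(f)=M$. Fenley and Potrie proved the conjecture for discretized Anosov flows \cite{FP22} and for non-wandering collapsed Anosov flows \cite{FP21}. Their classification \cite{FP25} then gave it for all non-wandering diffeomorphisms, and with it the ergodicity conjecture. Feng and Ures treated diffeomorphisms without periodic points \cite{FU25} and, recently, all collapsed Anosov flows \cite{FU26}. Together, \cite{FP25} and \cite{FU26} cover the chain-transitive case. We obtain the full statement.

\begin{mainthm}\label{thmA}
Let $f$ be a partially hyperbolic diffeomorphism of a closed 3-manifold whose fundamental group is not virtually solvable. Then $f$ is accessible.
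\end{mainthm}

The assumption on $\pi_1(M)$ cannot be dropped, as the time-one map of a constant-roof suspension shows.

\subsection{Existence of Anosov flows}

The time-one map of an Anosov flow is partially hyperbolic. The converse problem is the following.

\begin{qus}
If a closed 3-manifold with fundamental group of exponential growth admits a partially hyperbolic diffeomorphism, does it admit an Anosov flow?
\end{qus}

Positive answers were given for hyperbolic manifolds \cite{FP24}, for Seifert manifolds \cite{HP25}, for non-wandering diffeomorphisms with quasi-isometric center \cite{Fen24}, and for chain-transitive diffeomorphisms \cite{FP25}. With no further hypothesis we have:

\begin{mainthm}\label{thmB}
Let $M$ be a closed 3-manifold which admits a partially hyperbolic diffeomorphism. If $\pi_1(M)$ has exponential growth, then a finite cover of $M$ admits a topological Anosov flow.
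\end{mainthm}

\subsection{Classification}

Pujals' conjecture, as formulated in \cite{BW05}, compared transitive partially hyperbolic diffeomorphisms with three classical models. It holds when the center is quasi-isometric, by Feng \cite{Fen24} and, independently, Espitia, Martinchich and Potrie \cite{EMP}. It fails in general \cite{BGHP20}, and without recurrence its conclusion fails even for quasi-isometric center \cite{BPP16}.

Barthelm\'e, Fenley and Potrie \cite{BFP23} introduced collapsed Anosov flows to accommodate the new examples. They asked whether there are any others when $\pi_1(M)$ is not virtually solvable \cite[Question 1]{BFP23}. Fenley and Potrie \cite{FP25} showed that there are no other chain-transitive ones.

\begin{mainthm}\label{thmC}
Let $f$ be a partially hyperbolic diffeomorphism of a closed 3-manifold whose fundamental group is not virtually solvable. If the three invariant bundles are orientable and $Df$ preserves their orientations, then $f$ is a collapsed Anosov flow. In general, $f$ is a collapsed Anosov flow up to a finite lift and iterate.
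\end{mainthm}

The classification without chain transitivity has been announced in \cite{FP25} as forthcoming joint work of Fenley, Hammerlindl and Potrie, and it is observed in \cite{FU26} that it would imply Conjecture \ref{conj}. To our knowledge no proof has appeared. The announced approach is a theorem on transverse foliations that dispenses with Gromov hyperbolicity of the leaves. We take the opposite route and prove Gromov hyperbolicity from the dynamics.

\subsection{Geometry of the leaves}

Under the orientability assumptions of Theorem \ref{thmC}, Burago and Ivanov \cite{BI08} constructed invariant branching foliations $\mW^{cs}$ and $\mW^{cu}$, which are approximated by true foliations.

\begin{mainthm}\label{thmD}
Let $f$ be a partially hyperbolic diffeomorphism of a closed 3-manifold whose fundamental group is not virtually solvable. Assume that the invariant bundles are orientable and that $Df$ preserves their orientations. Then the foliations approximating $\mW^{cs}$ and $\mW^{cu}$ have no nonzero invariant transverse measure. In particular, the leaves of $\mW^{cs}$ and $\mW^{cu}$ in the universal cover are uniformly Gromov hyperbolic.
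\end{mainthm}

Gromov hyperbolicity was known for minimal foliations \cite[Theorem 5.1]{FP22}, hence for chain-transitive $f$. For Seifert manifolds it follows from the horizontality theorem of Hammerlindl and Potrie \cite{HP25}. The general statement was conjectured in \cite[Section 3.2]{EMP}.

\subsection{Remarks and organization}

Without recurrence, $\mW^{cu}$ may have a proper minimal set, and the difficulty is to control its complement. Our main tool is Theorem \ref{closed}: a boundary leaf with cyclic fundamental group contains a closed center leaf.

The idea is as follows. A lift of an iterate of $f$ and the generator of the cyclic group give an action of $\Z^2$ near the boundary leaf, and we tile one side of the leaf by translates of a compact set. If there is no closed center leaf, then a center leaf acts as a barrier that confines certain unstable rays to polynomially many tiles. Pulling these rays back traps the backward iterates of a stable arc in polynomially many unit balls. This contradicts the comparison of length and volume that goes back to Brin, Burago and Ivanov \cite{BBI04,BI08}.

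Theorems \ref{thmD} and \ref{closed} are proved here from published results. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} use in addition the preprint \cite{FP25}, and Theorem \ref{thmA} uses the preprint \cite{FU26}. The statements we take from them are recalled in Section \ref{s-class}. In two respects Theorems \ref{thmB} and \ref{thmC} say less than is known in the chain-transitive case. We do not remove the finite lift and iterate, and the flow is only topologically Anosov, since Shannon's smoothing theorem \cite{Sha21} requires transitivity.

Section \ref{s-pre} recalls the objects involved and proves two boundedness lemmas. Section \ref{s-bdry} describes boundary leaves, and Section \ref{s-closed} finds closed center leaves in them. Theorem \ref{thmD} is proved in Section \ref{s-measure}, and Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} in Section \ref{s-class}.

\section{Branching foliations and the target model}\label{s-pre}

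Until the end of Section \ref{s-measure}, $f$ satisfies the hypotheses of Theorem \ref{thmD}. We replace $f$ by an iterate whenever convenient. In particular, we assume that $\|Df|_{E^s}\|\leq\kappa$ and $\|Df^{-1}|_{E^u}\|\leq\kappa$ for some $\kappa<1$. The letter $C$ denotes constants that may change from line to line.

\subsection{Branching foliations}

The branching foliations $\mW^{cs}$ and $\mW^{cu}$ are $f$-invariant families of complete surfaces tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. Their leaves may merge but do not cross. If $f$ is dynamically coherent, we may take its invariant foliations instead.

From now on, \emph{leaf} means leaf in the universal cover $\wt M\cong\R^3$. We list the standard properties of $\mW^{cu}$; those of $\mW^{cs}$ are symmetric. See \cite{BI08}, \cite[Section 3]{BFFP23} and \cite[Section 3]{BFP23}.

\begin{itemize}
\item[(B1)] Each leaf is a properly embedded plane saturated by unstable leaves. It separates $\wt M$, so a stable leaf meets it at most once. Any other leaf lies in one of its two closed sides. Every point lies on a leaf. A sequence of leaves meeting a compact set has a subsequence that converges to a leaf, in the $C^1$ topology on compact sets.

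\item[(B2)] The set $\mL$ of leaves is a simply connected, possibly non-Hausdorff, 1-manifold oriented by $E^s$. Deck transformations and lifts of $f$ act on it preserving orientation. The leaves that meet a given stable leaf form an open interval of $\mL$, on which the crossing point is continuous and nondecreasing. The leaves through a given point form a compact interval. If $G_n\to G$ in $\mL$, then $G_n$ approaches $G$ uniformly on compact subsets of $G$.

\item[(B3)] For small $\epsilon>0$ there are a foliation $\mF^{cu}$ with $C^1$ leaves, tangent to a continuous plane field $\epsilon$-close to $E^c\oplus E^u$, and a map $M\to M$ that is $\epsilon$-close to the identity. The lift of this map sends each leaf of $\wt\mF^{cu}$ onto a leaf in $\mL$ by a diffeomorphism $C^1$-close to the inclusion, and identifies the two leaf spaces equivariantly.

\item[(B4)] Since $\pi_1(M)$ is not virtually solvable, $\mF^{cu}$ has no compact leaf \cite{HHU11}. Hence it has finitely many minimal sets \cite[Theorem 4.1.3]{HH87}.
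\end{itemize}

We regard sublaminations of $\mF^{cu}$ as closed $\pi_1(M)$-invariant subsets of $\mL$, and write $\Stab(L)$ for the stabilizer of a leaf $L$ in $\pi_1(M)$.

Stable and unstable leaves in $M$ are never closed. In $\wt M$, such a leaf cannot pass twice through a small foliation box, by (B1). Therefore, for every compact $Q\subset\wt M$,
\begin{equation}\label{length}
\length(W\cap Q)\leq C(Q)\quad\text{for every stable or unstable leaf } W.
\end{equation}
The constant is uniform over balls of a given radius.

A \emph{center leaf} of $L\in\mL$ is a connected component of $L\cap S$, where $S$ is a center-stable leaf. By (B1), center leaves are properly embedded lines in $L$ that cover $L$, do not cross one another, and are closed under limits. An unstable leaf meets a center leaf at most once. The closure of a side of a center leaf in $L$ is a \emph{center half-plane}.

If a deck transformation preserves a center leaf $c$, then it preserves some center-stable leaf containing $c$. Indeed, the center-stable leaves containing $c$ form an invariant compact interval, whose endpoints are fixed.

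\subsection{Collapsed Anosov flows}

A \emph{topological Anosov flow} on $M$ is an expansive flow that is generated by a continuous non-vanishing vector field and preserves a two-dimensional foliation; see \cite[Definition 2.1 and Theorem 5.9]{BFP23}. A \emph{self orbit equivalence} of the flow is a homeomorphism sending oriented orbits to oriented orbits.

\begin{defn}[\cite{BFP23}]
The diffeomorphism $f$ is a \emph{collapsed Anosov flow} if there are a topological Anosov flow $\phi_t$, a self orbit equivalence $\beta$, and a continuous map $h:M\to M$ homotopic to the identity, with the following properties. First, $f\circ h=h\circ\beta$. Second, $h$ is differentiable along the orbits of $\phi_t$, with nonzero derivative in $E^c$.
\end{defn}

\subsection{Two boundedness lemmas}

Let $\gamma$ be a deck transformation, possibly trivial, and put $\wh M=\wt M/\langle\gamma\rangle$. A hat denotes the projection of a $\gamma$-invariant set to $\wh M$.

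\begin{lem}\label{trap}
Let $F$ be a lift of a positive iterate of $f$ that commutes with $\gamma$, and let $J\subset\wt M$ be a nontrivial stable arc. Then the projection of $\bigcup_{n\geq0}F^{-n}J$ to $\wh M$ is unbounded.
\end{lem}

\begin{proof}
Otherwise there is a compact set $Q\supset J$ such that $F^{-n}J\subset\bigcup_b\gamma^bQ$ for all $n\geq0$. The compact set $F^{-1}Q$ meets only finitely many translates of $Q$. By induction, $F^{-n}J\subset\bigcup_{|b|\leq Cn}\gamma^bQ$. Then \eqref{length} gives $\length(F^{-n}J)\leq C(n+1)$, whereas this length is at least $\kappa^{-n}\length(J)$.
\end{proof}

The next lemma is a form of the homological consequences of tautness found by Plante \cite{Pla75} and Sullivan \cite{Sul76}.

\begin{lem}\label{taut}
For every compact set $Q\subset\wh M$ there is a compact set $Q'\subset\wh M$ with the following property. Let $G$ be a $\gamma$-invariant center-stable or center-unstable leaf, and let $Z\subset\wh G$ be a compact connected set whose frontier in $\wh G$ lies in $Q$. Then $Z\subset Q'$.
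\end{lem}

\begin{proof}
By (B3), it suffices to prove this for the approximating foliation $\mF$. After enlarging $Z$ and $Q$, we may assume that $Q$ is a compact submanifold and that $Z$ is a compact connected surface with nonempty boundary in $Q$.

Every leaf of $\mF$ is non-compact, so it meets a closed topological transversal. By compactness there are $R>0$ and a finite union $\delta$ of positively oriented closed transversals that meets every leafwise ball of radius $R$. Let $\wh\delta$ be its preimage in $\wh M$. Since $\wh G$ separates $\wh M$, each lifted transversal in $\wh\delta$ meets $\wh G$ at most once.

Choose a compact set $Q_1\supset Q$ such that every 1-cycle in $Q$ that bounds in $\wh M$ bounds in $Q_1$. Then $Z$ can be closed up to a 2-cycle by a chain in $Q_1$. This cycle is null-homologous, because $\wh M$ is aspherical with cyclic fundamental group. Hence a lifted transversal that misses $Q_1$ has zero intersection number with $Z$, and so misses $Z$. It follows that $Z\cap\wh\delta$ has at most $N$ points, where $N$ is the number of lifted transversals meeting $Q_1$.

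Every point of $Z$ is within distance $R$ of $\partial Z$ or of one of these $N$ points. As $Z$ is connected, it lies within distance $(2N+1)R$ of $Q$.
\end{proof}

\section{Boundary leaves}\label{s-bdry}

In this section and the next, $\Lambda\subsetneq\mL$ is a minimal sublamination. The map $f$ permutes the finitely many minimal sets, so we may assume that its lifts preserve $\Lambda$.

A \emph{boundary leaf} is a leaf of $\Lambda$ that is isolated in $\Lambda$ from one side. Such leaves exist because $\mL$ is connected. Reversing the orientation of $E^s$ if necessary, we consider only leaves isolated from above.

\subsection{The gap above a boundary leaf}

Let $L$ be a boundary leaf. For $x\in L$ and $t\in\R$, let $\sigma(x,t)$ be the point at signed distance $t$ from $x$ along its stable leaf. By (B1), $\sigma$ is a homeomorphism from $L\times\R$ onto an open subset of $\wt M$. We call $x$ the \emph{base} and $t$ the \emph{height} of $\sigma(x,t)$.

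The \emph{next leaf at $x$} is the lowest leaf of $\Lambda$ strictly above $L$ that meets the stable leaf of $x$. Let $\ell(x)\geq0$ be the height at which it does so, and put $\ell(x)=\infty$ if there is no such leaf. Since leaves can merge, $\ell(x)=0$ is possible. The following lemma is a dynamical version of Dippolito's description of complementary regions \cite{Dip78}.

\begin{lem}\label{gap}
Let $L$ be a boundary leaf.
\begin{enumerate}
\item The set $\{\ell<\infty\}$ is open. On it the next leaf is locally constant and $\ell$ is continuous. Moreover, $\ell$ is not identically zero.
\item The set $\{\ell\geq1\}$ is compact modulo $\Stab(L)$. It is nonempty for only finitely many $\pi_1(M)$-orbits of boundary leaves.
\item Some lift of a positive iterate of $f$ preserves $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $L'$ is the next leaf at $x$, then $L'$ meets the stable leaves of all points near $x$, and the interval $(L,L')$ contains no leaf of $\Lambda$. This gives the first assertions. If $\ell\equiv0$, then the next leaf is constant and contains $L$. This is impossible for two distinct properly embedded planes.

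(2) Let $x_i$ be points of boundary leaves $L_i$ with $\ell(x_i)\geq1$. After applying deck transformations and passing to a subsequence, the $x_i$ converge. For large $i$ and $j$, the leaf $L_j$ meets the stable leaf of $x_i$ at distance less than $1$ from $x_i$, so $L_j$ is not strictly above $L_i$. By symmetry $L_i=L_j$. Both assertions follow.

(3) Take $x\in L$ with $\ell(x)>0$, and a lift $\wt f$ of $f$. For all large $n$, the boundary leaf $\wt f^{-n}L$ has $\ell\geq1$ at $\wt f^{-n}x$. By (2), two of these leaves differ by a deck transformation.
\end{proof}

\subsection{Cyclic stabilizers}\label{ss-cyclic}

Assume from now on that $\Stab(L)=\langle\gamma\rangle$, where $\gamma$ may a priori be trivial. Then $\wh L$ is a plane or a cylinder. By Lemma \ref{gap}(3), after a further iterate, there is a lift $F$ of a positive iterate of $f$ that preserves $L$, commutes with $\gamma$, and preserves each end of $\wh L$.

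Choose a compact disc or essential annulus $A\subset\wh L$ whose interior contains the projection of $\{\ell\geq1\}$, and let $\wt A\subset L$ be its preimage. Each component of $L\setminus\inte\wt A$ corresponds to an end of $\wh L$, and on it the next leaf is constant by Lemma \ref{gap}(1). We denote these leaves by $L_+$ and $L_-$, with $L_+=L_-$ if there is only one end. They are invariant under $\gamma$ and $F$.

\begin{lem}\label{free}
The $\gamma$-invariant leaves do not accumulate on $L$ from above. In particular, $\gamma$ is nontrivial.
\end{lem}

\begin{proof}
Suppose they do. Choose a $\gamma$-invariant leaf $G>L$ so close to $L$ that it lies below $L_+$ and $L_-$ and meets the stable leaves of all points in a compact fundamental domain of $\wt A$. Then $G$ meets the stable leaf of every point of $L$, and $(L,G]$ contains no leaf of $\Lambda$.

The same holds for the $\gamma$-invariant leaves $G_n=F^{-n}G$. Let $t_n(x)$ be the height at which $G_n$ meets the stable leaf of $x$. The function $t_n$ is continuous and $\gamma$-invariant, and $0\leq t_n\leq\ell$. Let $Z_n\subset Y_n$ be the projections to $\wh M$ of
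\[
\{\sigma(x,t_n(x)):x\in\wt A\}\quad\text{and}\quad\{\sigma(x,t):x\in\wt A,\ 0\leq t\leq t_n(x)\}.
\]

The frontier of $Z_n$ in $\wh G_n$ lies within distance $1$ of $\partial A$. By Lemma \ref{taut}, all the $Z_n$ lie in one compact set. The frontier of $Y_n$ in $\wh M$ is contained in the union of $A$, $Z_n$ and the 1-neighborhood of $\partial A$. So it lies in a compact submanifold $Q$ independent of $n$. Since $Y_n$ is compact, it misses the unbounded components of $\wh M\setminus Q$. Hence all the $Y_n$ lie in one compact set.

As $G\neq L$, there is $x$ with $t_0(x)>0$. Let $J=\sigma(\{x\}\times[0,t_0(x)])$. For large $n$ we have $\ell(F^{-n}x)\geq\length(F^{-n}J)\geq1$. So $F^{-n}x\in\wt A$, and $F^{-n}J$ projects into $Y_n$. This contradicts Lemma \ref{trap}.
\end{proof}

By Lemma \ref{free}, a small interval $(L,G']$ contains no leaf of $\Lambda$ and no fixed point of $\gamma$. Replacing $\gamma$ by $\gamma^{-1}$ if necessary, we assume that $\gamma$ moves its points upward. Put
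\[
I=\bigcup_{b\in\Z}\gamma^b(L,G'].
\]
This is an open interval of $\mL$, disjoint from $\Lambda$, on which $\gamma$ acts as a translation. For $G\in I$ we have $\gamma^{-b}G\to L$ as $b\to+\infty$. The interval $I$ does not depend on the small interval chosen, so $F(I)=I$.

\section{Closed center leaves}\label{s-closed}

The following theorem is the main result of this section. Applied to $f^{-1}$, it gives the same statement for $\mW^{cs}$.

\begin{thm}\label{closed}
Let $\Lambda\subsetneq\mL$ be a minimal sublamination, and let $L$ be a boundary leaf with $\Stab(L)=\langle\gamma\rangle$. Then $\gamma$ is nontrivial and preserves a center leaf of $L$.
\end{thm}

We keep the notation of Section \ref{ss-cyclic}. By Lemma \ref{free}, only the existence of the center leaf remains to be proved.

\subsection{Tiles}

Let
\[
U=\{x\in L:\ \sigma(x,t)\text{ lies on a leaf of $I$ for some }t>0\}.
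\]
This set is invariant under $F$ and $\gamma$. We will use the following observation.

\begin{itemize}
\item[($*$)] Let $X\subset L$ be connected. If $G\in I$ meets the stable leaf of some point of $X$ and does not contain $X$, then $G$ passes through a point $\sigma(x,t)$ with $x\in X$ and $t>0$.
\end{itemize}

This is clear if $G\cap X=\emptyset$. Otherwise, take $x\in X\setminus G$ close to a point of the frontier of $G\cap X$ in $X$. Applying ($*$) with $X=L$ and $G$ close to $L$ shows that $U\neq\emptyset$.

Let $K$ be the closure of the set of $x\in L$ such that $\sigma(x,1)$ lies on a leaf of $I$. Since $I\cap\Lambda=\emptyset$, we have $\ell\geq1$ on $K$, so $K$ is compact modulo $\gamma$. Moreover $K\subset U$. Indeed, for $x\in K$, a leaf through $\sigma(x,1/2)$ crosses nearby stable leaves at heights in $(0,1)$, so it lies between $L$ and a leaf of $I$.

Fix a compact set $K_0$ with $K=\bigcup_b\gamma^bK_0$, and a Lipschitz constant $\lambda>1$ for $F^{-1}$. The \emph{tiles} are the sets
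\[
D_{a,b}=F^a\gamma^bD,\qquad D=\sigma(K_0\times[1,\lambda]),\qquad a\geq0,\ b\in\Z.
\]
The \emph{base} of $D_{a,b}$ is $F^a\gamma^bK_0$.

\begin{lem}\label{tiles}
The tiles have the following properties.
\begin{enumerate}
\item Let $w$ be a point of height in $(0,1]$ that lies on a leaf of $I$. Let $a\geq0$ be the least integer such that $F^{-a}w$ has height at least $1$. Then $w\in D_{a,b}$ for some $b$.
\item For every $G_1\in I$ there is $C$ such that no leaf of $(L,G_1]$ meets a tile $D_{a,b}$ with $b\geq C(a+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The point $F^{-a}w$ lies on a leaf of $I$ and has height in $[1,\lambda]$. So its base is in $K$.

(2) By (B2), leaves close to $L$ meet the stable leaves of $K_0$ at heights less than $1$. So there is $G''\in I$ such that no leaf of $(L,G'']$ meets $D$. Choose an integer $C>0$ with $F^{-1}G_1\leq\gamma^CG_1$ and $\gamma^{-C}G_1\leq G''$. If $G\in(L,G_1]$ and $b\geq C(a+1)$, then
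\[
\gamma^{-b}F^{-a}G\leq\gamma^{Ca-b}G_1\leq G''.
\]
Hence $G$ misses $D_{a,b}$.
\end{proof}

\subsection{Center half-planes as barriers}

\begin{defn}
A center half-plane $H\subset L$ is \emph{admissible} if there is $C$ such that, for every $a\geq0$, at most $C(a+1)$ integers $b\leq0$ satisfy $H\cap F^a\gamma^bK_0\neq\emptyset$.
\end{defn}

\begin{prop}\label{barrier}
An admissible center half-plane is disjoint from $U$.
\end{prop}

\begin{proof}
Suppose that $H$ is admissible and that $x_0\in H\cap U$. Let $G_1\in I$ meet the stable leaf of $x_0$ at positive height. Call a tile \emph{relevant} if its base meets $H$ and the tile meets a leaf of $(L,G_1]$. By admissibility and Lemma \ref{tiles}(2),
\begin{equation}\label{count}
\#\{b: D_{a,b}\text{ is relevant}\}\leq C(a+1)\quad\text{for every }a\geq0.
\end{equation}

\smallskip
\noindent\emph{Step 1: choice of a stable arc.}
Let $G_*$ be the supremum of the leaves of $[L,G_1]$ that contain $H$. A limit of such leaves through $x_0$ is a leaf containing $H$. It lies with $G_*$ in the interval of leaves meeting the stable leaf of $x_0$, so it equals $G_*$. Thus $H\subset G_*$, and $G_*<G_1$.

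Let $Q$ be the intersection of $H$ with the union of the bases of the relevant tiles $D_{0,b}$. It is compact by \eqref{count}. Choose $G_0\in(G_*,G_1]$ so close to $G_*$ that every leaf of $[G_*,G_0]$ meets the stable leaf of every point of $Q$ at height less than $1$. Then
\begin{equation}\label{ceiling}
\text{no leaf of $(G_*,G_0]$ meets }\sigma(H\times\{1\}).
\end{equation}
Indeed, by Lemma \ref{tiles}(1) a point of intersection would lie in a relevant tile $D_{0,b}$, so its base would be in $Q$.

The leaf $G_0$ meets the stable leaf of $x_0$ and does not contain $H$. By ($*$), it passes through a point $\sigma(x_1,t_1)$ with $x_1\in H$ and $t_1>0$. Let $J$ be a nontrivial compact stable arc with base $x_1$ and heights in $(0,\min\{t_1,1\})$. Every point of $J$ lies on a leaf of $(G_*,G_0]$.

\smallskip
\noindent\emph{Step 2: unstable rays from $J$.}
The wall $\sigma(\partial H\times\R)$ is a connected open subset of a center-stable leaf, so unstable leaves cross it in only one direction. For $z\in J$, let $\rho_z$ be the unstable ray from $z$ in the direction that crosses the wall into $\sigma(H\times\R)$.

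We claim that $\rho_z\subset\sigma(H\times(0,1))$. The set $\sigma(H\times[0,1])$ is closed, and its frontier is contained in the union of $L$, $\sigma(H\times\{1\})$ and the wall. The ray does not meet $L$, because $L$ is saturated by unstable leaves and $z\notin L$. It stays in a leaf of $(G_*,G_0]$, so it misses $\sigma(H\times\{1\})$ by \eqref{ceiling}. Finally, it cannot leave through the wall. This proves the claim. In particular, each point of $\rho_z$ lies in a tile given by Lemma \ref{tiles}(1), and this tile is relevant.

Let $n$ be so large that all points of $F^{-n}J$ have height greater than $1$. A point $w\in\rho_z$ such that $F^{-n}w$ has height at least $1$ lies in a relevant tile with $a\leq n$. By \eqref{count} there are at most $Cn^2$ such tiles, and by \eqref{length} the ray cannot stay in their union. So there is a first point $z_n\in\rho_z$ such that $F^{-n}z_n$ has height exactly $1$.

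The unstable arc $\alpha$ from $z$ to $z_n$ is covered by the relevant tiles with $a\leq n$. Its endpoint $z_n$ lies in a relevant tile $D_{n,b}$.

\smallskip
\noindent\emph{Step 3: length against volume.}
For each tile, the set $\gamma^{-b}F^{-a}(\alpha\cap D_{a,b})$ lies in the intersection of $D$ with one unstable leaf. Its length is bounded by \eqref{length}. Since $F^{-1}$ contracts unstable lengths, for every $k\geq0$ we get
\[
\length(F^{-n-k}\alpha)\leq Cn^2\kappa^k,
\]
with $C$ independent of $z$, $n$ and $k$. Choose $k=k(n)=O(\log n)$ so that the right-hand side is at most $1$. Then $F^{-n-k}z$ is within distance $1$ of
\[
F^{-n-k}z_n\in\gamma^bF^{-k}D.
\]
By \eqref{count}, $b$ takes at most $C(n+1)$ values as $z$ ranges over $J$.

The compact set $D$ is covered by $C\lambda^{3k}$ balls of radius $\lambda^{-k}$, so $F^{-k}D$ is covered by $C\lambda^{3k}$ unit balls. Thus $F^{-n-k}J$ is covered by at most $C(n+1)\lambda^{3k}$ balls of radius $2$. This number is bounded by a polynomial in $n$. By \eqref{length}, so is the length of $F^{-n-k}J$. But this length is at least $\kappa^{-n}\length(J)$, a contradiction.
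\end{proof}

\subsection{Proof of Theorem \ref{closed}}

Call a center half-plane $H$ \emph{free} if $\inte H\cap\gamma(\inte H)=\emptyset$.

\begin{lem}\label{freehalf}
A free half-plane is disjoint from $U$.
\end{lem}

\begin{proof}
The map $\gamma$ is an orientation-preserving homeomorphism of the plane $L$ without fixed points. By Brouwer's lemma \cite[Proposition 1.3]{Fra88}, an open disc disjoint from its image is disjoint from all its other iterates. So the translates of a free half-plane $H$ have pairwise disjoint interiors.

Along their boundaries, $E^u$ points into all of these translates or out of all of them. An unstable leaf that meets a translate therefore has its positive end, respectively its negative end, in the interior of that translate. Hence an unstable leaf meets at most one translate of $H$.

Cover $K_0$ by $N$ small boxes. In each box, choose an unstable leaf that is crossed by every center leaf meeting the box. Every center half-plane that meets $K_0$ meets one of these $N$ unstable leaves. So at most $N$ translates of a free half-plane meet $K_0$.

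Since $F^{-a}H$ is free for every $a$, it follows that $H$ is admissible. Proposition \ref{barrier} applies.
\end{proof}

\begin{lem}\label{limit}
Assume that $\gamma$ preserves no center leaf of $L$. Let $H$ be a center half-plane with $gH\subset H$, where $g=\gamma^{\pm1}$. Then $H_\infty=\bigcap_{b\geq0}g^bH$ is disjoint from $U$.
\end{lem}

\begin{proof}
The set $H_\infty$ is closed, $\gamma$-invariant, and different from $L$. Let $w$ be a point of its frontier. Every neighborhood of $w$ meets $g^b\partial H$ for all large $b$. So a subsequence of these center leaves converges to a center leaf $c_w\subset H_\infty$ through $w$.

The sets $L\setminus g^bH$ are connected, increase with $b$, and miss $c_w$. They therefore lie on one side of $c_w$, and the center half-plane $H_w$ on the other side is contained in $H_\infty$. By the convergence to $c_w$, the sets $H_\infty$ and $H_w$ coincide near each point of $c_w$. Hence $\inte H_w$ is a component of $\inte H_\infty$, and every point of $H_\infty$ lies in some $H_w$.

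Now $\gamma$ permutes the components of $\inte H_\infty$, and $\gamma c_w\neq c_w$. So each $H_w$ is free, and Lemma \ref{freehalf} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Suppose that $\gamma$ preserves no center leaf of $L$. Take $x\in U$ and a center leaf $c$ through $x$. Let $H$ be the center half-plane bounded by $c$ that contains $\gamma c$, and let $H'$ be the other one.

One of $\gamma H$ and $\gamma H'$ is contained in $H$. If $\gamma H'\subset H$, then $H'$ is free and contains $x$, contrary to Lemma \ref{freehalf}. So $\gamma H\subset H$, and consequently $\gamma^{-1}H'\subset H'$. By Lemma \ref{limit},
\begin{equation}\label{empty}
U\cap\bigcap_{b\geq0}\gamma^bH=\emptyset\qquad\text{and}\qquad U\cap\bigcap_{b\geq0}\gamma^{-b}H'=\emptyset.
\end{equation}

Since $K_0\subset U$ is compact and $F^{-1}x\in U$, there is an integer $m>0$ such that
\[
K_0\cap\gamma^mH=\emptyset\qquad\text{and}\qquad F^{-1}x\in\inte\gamma^{-m}H.
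\]
Center leaves do not cross, so $F^{-1}c\subset\gamma^{-m}H$. Thus one of $F^{-1}H$ and $F^{-1}H'$ is contained in $\gamma^{-m}H$. If it were $F^{-1}H'$, then for all $b\geq0$ we would have
\[
F^{-1}x\in F^{-1}H'\subset\gamma^bF^{-1}H'\subset\gamma^{b-m}H,
\]
contrary to \eqref{empty}. So $F^{-1}H\subset\gamma^{-m}H$, and by induction $F^{-a}H\subset\gamma^{-ma}H$.

If $H$ meets $F^a\gamma^bK_0$, then $\gamma^{-b-ma}H$ meets $K_0$, and therefore $b>-m(a+1)$. Hence $H$ is admissible. Since $x\in H\cap U$, this contradicts Proposition \ref{barrier}.
\end{proof}

\section{Absence of transverse measures}\label{s-measure}

\subsection{Minimal sets without holonomy}

A sublamination $\Lambda$ has \emph{trivial holonomy} if every deck transformation fixing a leaf $L\in\Lambda$ fixes all leaves of $\Lambda$ in a neighborhood of $L$.

\begin{prop}\label{noholonomy}
Let $\Lambda$ be a minimal sublamination with trivial holonomy whose leaves have cyclic stabilizers. Then $\Lambda=\mL$.
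\end{prop}

\begin{proof}
Suppose not. Let $L$ be a boundary leaf, and use the notation of Section \ref{ss-cyclic}. Call a center leaf \emph{closed} if it is $\gamma$-invariant. By Theorem \ref{closed}, $\wh L$ is a cylinder and $L$ contains a closed center leaf $c_0$.

\smallskip
\noindent\emph{Step 1: there are closed center leaves arbitrarily far out in both ends of $\wh L$.}
A leaf $G\in\Lambda$ close to $L$ is $\gamma$-invariant. So it meets the local stable leaves of $c_0$ in a closed center leaf $c(G)$, which is uniformly close to $c_0$.

The limit set in $M$ of an end of the leaf of $\mF^{cu}$ corresponding to $\wh L$ is compact and saturated, so it is the whole minimal set. Hence there are points $x_i\in L$ going out this end, and deck transformations $g_i$, such that $g_iL\to L$ and $g_ix_i$ converges to a point of $c_0$.

The center leaf $g_i^{-1}c(g_iL)\subset L$ is invariant under $g_i^{-1}\gamma g_i$, which is a nontrivial power of $\gamma$. As it does not cross its translates, it is closed. Its projection to $\wh L$ has bounded diameter and passes near the projection of $x_i$. This proves Step 1.

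\smallskip
\noindent\emph{Step 2: unstable leaves between closed center leaves.}
Let $G\in\mL$ be invariant under $\gamma$ and $F$, and let $c_1,c_2$ be closed center leaves of $G$. The closed region between them projects to a compact subset of the cylinder $\wh G$. No unstable ray stays in this region, for the Poincar\'e--Bendixson theorem would give a closed unstable leaf. An unstable leaf meets each $c_i$ at most once. So every unstable leaf that meets the region crosses both $c_1$ and $c_2$. By compactness, the unstable arcs from $c_1$ to $c_2$ have bounded length.

Apply this to a closed center leaf $c\subset G$ and to $F^{-1}c$. Every point of $F^{-n-1}c$ is then within distance $C\kappa^n$ of $F^{-n}c$. Hence
\begin{equation}\label{bounded}
\bigcup_{n\geq0}F^{-n}c\quad\text{has bounded projection to }\wh M.
\end{equation}

\smallskip
\noindent\emph{Step 3: conclusion.}
By Step 1, there is a closed center leaf $c\subset L\setminus\wt A$ along which the next leaf is $L_+$. Let $S$ be a $\gamma$-invariant center-stable leaf containing $c$, and put
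\[
B=\{\sigma(x,t):x\in c,\ 0\leq t\leq\ell(x)\}\subset S.
\]
The set $\wh B$ is compact and connected. The frontier of $B$ in $S$ is contained in $c\cup c_+$, where $c_+=\{\sigma(x,\ell(x)):x\in c\}$ is a closed center leaf of $L_+$.

By \eqref{bounded}, applied in $L$ and in $L_+$, the frontiers of the sets $F^{-n}B\subset F^{-n}S$ project into one compact subset of $\wh M$. By Lemma \ref{taut}, so do the sets $F^{-n}B$ themselves. Lemma \ref{trap} now shows that $B$ contains no nontrivial stable arc. That is, $c\subset L_+$.

By Steps 1 and 2, every unstable leaf of $L$ meets $c$. Since $L_+$ is saturated by unstable leaves, $L\subset L_+$. This is impossible, as $L\neq L_+$.
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

We use Candel's uniformization theorem. It applies to our foliations after the leaves are smoothed by an isotopy \cite{Cal01}.

\begin{thm}[{\cite[Section 4]{Can93}}]\label{candel}
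Let $X$ be a compact lamination by oriented surfaces with a leafwise Riemannian metric. If $X$ has no nonzero invariant transverse measure, then every leaf is conformally hyperbolic. If every leaf is conformally hyperbolic, then the leafwise Poincar\'e metric is continuous on $X$, and every nonzero invariant transverse measure has negative Euler characteristic.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmD}]
By symmetry we consider only $\mF^{cu}$. Suppose that it has a nonzero invariant transverse measure $\mu$, and let $\Lambda_0\subset\mL$ be its support. There are no compact leaves, so $\mu$ has no atoms.

The lamination $\Lambda_0$ has trivial holonomy. Indeed, suppose that $g$ fixes a leaf $L$ and moves a nearby leaf $G$. The intervals from $L$ to $g^{-1}G$, $G$ and $gG$ have equal measure. So the interval between $g^{-1}G$ and $gG$ has measure zero, and $G\notin\Lambda_0$.

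The bundle $T\mF^{cu}$ is isomorphic to the trivial bundle $E^c\oplus E^u$, so $\mu$ has Euler characteristic zero. By Theorem \ref{candel}, some leaf $P$ of $\mF^{cu}$ in the support of $\mu$ is not conformally hyperbolic. Being non-compact, $P$ is a plane or a cylinder. Let $\Lambda\subset\Lambda_0$ be a minimal set in the closure of $P$.

Take $L\in\Lambda$. A finitely generated subgroup of $\Stab(L)$ fixes all leaves of $\Lambda_0$ near $L$. Among them is a lift of $P$, so the subgroup is cyclic. The group $\Stab(L)$ is free, being the fundamental group of a non-compact surface, and hence it is cyclic. Proposition \ref{noholonomy} gives $\Lambda=\mL$. Thus $\mu$ has full support and all leaves have cyclic stabilizers.

The rest is classical. Integrating $\mu$ gives a continuous function $\varphi:\wt M\to\R$ that is constant on the leaves of $\wt\mF^{cu}$ and strictly increasing along positive transversals. It satisfies $\varphi\circ g=\varphi+\chi(g)$ for a homomorphism $\chi:\pi_1(M)\to\R$. Take a smooth flow on $M$ positively transverse to $\mF^{cu}$. By compactness, $\varphi$ increases by a definite amount in unit time along its lifted orbits. So every lifted orbit meets $\varphi^{-1}(0)$ exactly once, and $\wt M\cong\varphi^{-1}(0)\times\R$.

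Hence $\varphi^{-1}(0)$ is connected, and so it is a single leaf. Its stabilizer is $\ker\chi$, which is therefore cyclic. Then $\pi_1(M)$ is solvable, contrary to our assumption.

So $\mF^{cu}$ has no invariant transverse measure. By Theorem \ref{candel} and (B3), the leaves in $\mL$ are uniformly quasi-isometric to the hyperbolic plane.
\end{proof}

\section{Classification and accessibility}\label{s-class}

\subsection{Transverse foliations}

Let $\mF_1,\mF_2$ be transverse Reebless foliations of a closed 3-manifold with Gromov hyperbolic leaves, and let $\mG=\mF_1\cap\mF_2$. A leaf $L$ of $\wt\mF_i$ is a \emph{bubble leaf} if there is a point $\xi$ of its ideal circle to which both rays of every leaf of $\wt\mG$ in $L$ converge. We will not need the definition of a generalized Reeb surface.

\begin{thm}[{\cite[Theorem B]{FP25}}]\label{FP}
One of the following holds:
\begin{enumerate}
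\item $\mG$ has a generalized Reeb surface in a leaf of $\mF_1$ or $\mF_2$;
\item each of $\mF_1$ and $\mF_2$ has a nonempty closed sublamination made of bubble leaves;
\item the leaves of $\wt\mG$ are uniform quasigeodesics in the leaves of $\wt\mF_1$ and $\wt\mF_2$.
\end{enumerate}
If both foliations are minimal, then \textup{(2)} occurs only when they are weak stable foliations of suspension Anosov flows.\footnote{In \cite{FP25} this sentence refers to ``the last option''. The bubble alternative is the one meant, since (3) holds for the weak foliations of the geodesic flow of a hyperbolic surface.}
\end{thm}

The next statement is the step by which Fenley and Potrie pass from Theorem \ref{FP} to partially hyperbolic dynamics. They use chain transitivity only to know that the foliations are minimal with Gromov hyperbolic leaves.

\begin{thm}[{\cite{FP25}, \cite[Theorems B and D]{BFP23}}]\label{FP2}
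Let $f$ be a partially hyperbolic diffeomorphism of a closed 3-manifold that preserves orientations of its three bundles. Let $\mF_1=\mF^{cs}$ and $\mF_2=\mF^{cu}$ be sufficiently close approximations of its branching foliations, and assume that their leaves are Gromov hyperbolic. Then alternative \textup{(1)} does not occur, and alternative \textup{(3)} implies that $f$ is a collapsed Anosov flow.
\end{thm}

Gromov hyperbolicity alone is thus not enough: we must also exclude bubble sublaminations of non-minimal foliations. This is the second use of Theorem \ref{closed}.

\subsection{Proof of Theorem \ref{thmC}}

Assume first that $f$ preserves orientations of the three bundles. By Theorem \ref{thmD}, Theorems \ref{FP} and \ref{FP2} apply to $\mF^{cs}$ and $\mF^{cu}$. It remains to exclude alternative (2).

Suppose it holds, and let $\Lambda$ be a minimal sublamination of $\mF^{cu}$ made of bubble leaves. Give the leaves the hyperbolic metric of Theorem \ref{candel}. For $L\in\Lambda$, the group $\Stab(L)$ is a torsion-free Fuchsian group that fixes the point $\xi$. It has no parabolic element, because the injectivity radius of the leaves is bounded below. So it is trivial or generated by a hyperbolic element $\gamma$.

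If $\Lambda\neq\mL$, take $L$ to be a boundary leaf. By Theorem \ref{closed}, $\gamma$ is nontrivial and preserves a center leaf $c\subset L$. It also preserves a center-stable leaf $S\supset c$. The surfaces $L$ and $S$ are uniformly transverse, and the corresponding leaves of $\wt\mF^{cu}$ and $\wt\mF^{cs}$ are $\gamma$-invariant and $C^1$-close to them. These two leaves therefore meet near $c$ in a single $\gamma$-invariant leaf of $\wt\mG$. Its rays converge to the two distinct fixed points of $\gamma$, which is impossible in a bubble leaf.

Hence $\mF^{cu}$ is minimal. The same argument applied to $f^{-1}$ shows that $\mF^{cs}$ is minimal. By the last assertion of Theorem \ref{FP}, $M$ carries a suspension Anosov flow, so $\pi_1(M)$ is solvable. This contradiction shows that $f$ is a collapsed Anosov flow.

In general, consider the cover of $M$ whose fiber over $x$ is the set of orientations of the three lines $E^s(x)$, $E^c(x)$, $E^u(x)$. The derivative $Df$ defines a lift of $f$ to this cover that preserves the tautological orientations. An iterate of the lift preserves a connected component $M'$. The group $\pi_1(M')$ has finite index in $\pi_1(M)$, so it is not virtually solvable, and the first case applies. \qed

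\begin{rmk}
Suppose that $f$ has quasi-isometric center and satisfies the hypotheses of Theorem \ref{thmD}. Then $f$ is dynamically coherent and its center leaf space is Hausdorff, with no recurrence assumption \cite{EMP}. As explained in \cite[Section 3.2]{EMP}, Gromov hyperbolicity is then all that is needed to apply \cite{FP23} and \cite[Theorem D]{BFP23}. So Theorem \ref{thmD} shows, without using \cite{FP25}, that the center foliation is the orbit foliation of a topological Anosov flow, of which $f$ is a self orbit equivalence. By \cite{BPP16}, no iterate of $f$ need be a discretized Anosov flow.
\end{rmk}

\subsection{Proof of Theorem \ref{thmA}}

We use the following result of Feng and Ures, which has no recurrence hypothesis.

\begin{thm}[{\cite[Theorem 1.1]{FU26}}]
A $C^1$ collapsed Anosov flow on a closed 3-manifold whose fundamental group is not virtually solvable is accessible.
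\end{thm}

By Theorem \ref{thmC} and this result, a lift of an iterate of $f$ to a finite cover is accessible. Its stable and unstable arcs project to stable and unstable arcs of $f$. Hence $f$ is accessible. \qed

\subsection{Proof of Theorem \ref{thmB}}

If $\pi_1(M)$ is not virtually solvable, then Theorem \ref{thmC} gives a collapsed Anosov flow, and hence a topological Anosov flow, on a finite cover of $M$. If $\pi_1(M)$ is virtually solvable and has exponential growth, then $M$ is finitely covered by the mapping torus of a hyperbolic automorphism of $\mathbb T^2$; see \cite{HP15}. This cover carries the suspension flow. \qed

\end{document}
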